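\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\begin{document}

\title{The Gap along the Adiabatic Passage to a Heisenberg Antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{
Ultracold bosons have been steered from a N\'eel state towards the ground state of the antiferromagnetic Heisenberg chain by ramping down a staggered field $h$ \cite{Sun}.
The spectral gap limits how fast such a passage can run.
Field theory predicts a gap with the exponent $2/3$ \cite{OA}, whereas the best proven bound is linear in $h$ \cite{RT,BGLW}.
Here, we prove the predicted exponent.
On a ring of $N=2^n$ spins, the gap is $\max\{1/N,h^{2/3}\}^{1+o(1)}$ uniformly along the passage, and the staggered magnetization of a long ring is $h^{1/3+o(1)}$.
It follows that control of the staggered field alone prepares the antiferromagnet, with any fixed many-body fidelity, in a time almost linear in $N$.
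}

\bigskip

Cold-atom simulators reach magnetic ground states by slowly deforming a simple state of low entropy \cite{Sorensen,Lubasch}.
Sun \emph{et al.} reversed the sign of bosonic superexchange in a 70-site chain and swept a staggered field for 60 ms, reaching a nearest-neighbor correlation of $-0.44(3)$ \cite{Sun}.
A related strategy has since brought fermions into the cryogenic regime \cite{Xu}.
Sun \emph{et al.} optimized their ramp empirically and identified the small gap as one of its limitations.
To know how the method scales, one needs the gap at every point of the sweep.

Oshikawa and Affleck used bosonization to predict a gap proportional to $h^{2/3}|\ln h|^{1/6}$ \cite{OA}, which accounts for measurements on copper benzoate \cite{Dender}.
No exact solution is known in the staggered field, and rigorous bounds are recent.
Rayudu and Takahashi derived a gap proportional to $h$ from the Lee--Yang theorem \cite{RT}.
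Bravyi, Gosset, Liu and Wong proved a gap of at least $h$, in our normalization \cite{BGLW}, and Wei extended their argument to complex generators \cite{Wei}.
These bounds hold for all coupling strengths, including decoupled spins, so they cannot detect the enhancement caused by exchange.
To our knowledge, no size-independent lower bound with an exponent below one has been proved for the chain.

Here, we determine the exponent from both sides.
We study the spin Hamiltonian of Ref.~\cite{Sun} on a ring, in units where $J=\hbar=1$,
\begin{equation}
\hat H=\sum_{j=1}^{N}\left[\hat{\mathbf S}_j\cdot\hat{\mathbf S}_{j+1}-h(-1)^j\hat S^z_j\right],\qquad h=|\delta_s|/J .
\label{eq:H}
\end{equation}
The sign of the staggered bias $\delta_s$ only exchanges the sublattices.
Let $\Delta_N(h)$ be the difference between the two lowest eigenvalues, counted with multiplicity over all magnetization sectors.
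Let $m_N(h)=N^{-1}\sum_j(-1)^j\langle\hat S^z_j\rangle$ be the staggered magnetization of the ground state.

\medskip\noindent
\textbf{Theorem.}
\emph{For every $\epsilon>0$ there is a constant $C_\epsilon$ with the following property.
Let $N\ge4$ be a power of two, let $0\le h\le1$, and put $s=\max\{1/N,h^{2/3}\}$. Then}
\begin{equation}
C_\epsilon^{-1}s^{1+\epsilon}\le\Delta_N(h)\le C_\epsilon s^{1-\epsilon},
\qquad
m_N(h)\le C_\epsilon s^{1/2-\epsilon}.
\label{eq:main}
\end{equation}
\emph{Moreover, as $h\to0$, uniformly over such $N\ge1/h$,}
\begin{equation}
\Delta_N(h)=h^{2/3+o(1)},\qquad m_N(h)=h^{1/3+o(1)} .
\label{eq:exponents}
\end{equation}

The exponent has a geometric origin.
In imaginary time, the chain is a gas of loops, each carrying one of the two N\'eel orientations \cite{AN}.
A loop of length $\ell$ that opposes the field is suppressed by $e^{-h\ell}$, and a state of nonzero magnetization requires such a loop to wind around the time direction.
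At zero field, a loop of diameter $a$ has a length of about $a^{3/2}$.
The suppression therefore sets in at $a=h^{-2/3}$, and the gap is about $1/a$.

Typical loop lengths do not prove this, because an excitation could follow a rare short loop.
We show that, outside an event of stretched-exponentially small probability, \emph{every} arc of diameter $a$ in a box of that scale has length at least $a^{3/2-\epsilon}$.
The inputs are crossing estimates for the random-cluster model \cite{DST,DLM} and its two-arm exponent on the square lattice, recently obtained by Chen \emph{et al.} \cite{Chen} from Ref.~\cite{DKLM}.

These tools apply only at zero field.
In the closest earlier result, the $h^{8/15}$ mass of the planar Ising model \cite{CJN}, the random-cluster measure keeps its monotonicity in the field.
We know of no such property for our loops.
Instead, we show that the field changes the free energy of a box of side $h^{-2/3}$ by much less than the cost of a short arc.
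Reflection positivity then carries the estimate on short arcs over to nonzero field.

The sweep conserves the magnetization, so excitations within the spin-balanced sector also matter.
A determinant inequality shows that none of them lies below the lowest magnetized state.
The upper bound on the gap comes from a slow twist of the spins \cite{AL}.

The theorem gives a guarantee for state preparation.

\medskip\noindent
\textbf{Corollary.}
\emph{Fix $\epsilon,\eta>0$, and let $N\ge4$ be a power of two.
There is a decreasing, piecewise constant sweep $h(t)$, of duration at most $C_{\epsilon,\eta}N^{1+\epsilon}$, that takes the N\'eel state to the ground state at $h=0$ with fidelity at least $1-\eta$.}

\medskip
The sweep uses the dephasing method of Boixo, Knill and Somma \cite{BKS}.
Halving the field takes a time of about $Nhm_N/\Delta_N^2$, and Eq.~(\ref{eq:main}) makes this at most $N^{1+o(1)}$ at every scale.
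With only the bounds $\Delta_N\ge\max\{h,2/N\}$ and $m_N\le1/2$, the same estimate gives a time of order $N^2$.

In summary, we have proved the Oshikawa--Affleck exponents and determined the gap, up to a subpolynomial factor, along the passage used to create the bosonic antiferromagnet.
The advance is theoretical, and we report no experiment or simulation.
It concerns the spin model (\ref{eq:H}), without heating or motional defects.
The constants are not explicit, so they give no numerical prediction for 70 sites.
The restriction to rings of length $2^n$ comes from the tilings in the proof.
Open chains and the predicted logarithmic factor remain to be treated.

\bigskip
\begin{center}
\textbf{METHODS AND SUPPLEMENTARY MATERIALS}
\end{center}
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}

\subsection{Loop representation}

Distances in space-time are measured in the maximum norm, and $\Lambda_r(x)$ is the square of radius $r$ about $x$.
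Vertical sides of boxes lie midway between sites, and roundings of order one are suppressed.
The symbol $\int dx$ denotes a sum over sites and an integral over time.
Positive constants $c,C$ may change from line to line.

We recall the representation of Ref.~\cite{AN}.
Rotate the odd spins by $\pi$ about the $z$ axis, and call $\sigma_j=2(-1)^jS^z_j$ the color of site $j$. Then
\begin{equation}
\hat{\mathbf S}_j\cdot\hat{\mathbf S}_{j+1}=\tfrac14-\tfrac12\hat Q_j,\qquad
\hat Q_j=\sum_{\sigma,\sigma'=\pm1}|\sigma\sigma\rangle\langle\sigma'\sigma'| .
\end{equation}
Expanding $\mathrm{tr}\,e^{-\beta\hat H}$ gives a Poisson process of horizontal bridges, of rate $1/2$ per bond, on the $N\times\beta$ torus.
A bridge joins the two world lines below it, and also the two above it.
The world lines thus form non-crossing loops $\gamma$, each of constant color.
A colored loop has weight $e^{h\sigma_\gamma\ell(\gamma)/2}$, where the \emph{length} $\ell$ always means total vertical length.

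Write $\mathbb P_h$ for the resulting probability measure.
On bridge configurations,
\begin{equation}
\frac{d\mathbb P_h}{d\mathbb P_0}=\frac{F_h}{\mathbb E_0F_h},\qquad
F_h=\prod_\gamma\cosh\frac{h\ell(\gamma)}2,\qquad
\mathbb E_0F_h=\frac{\mathrm{tr}\,e^{-\beta\hat H(h)}}{\mathrm{tr}\,e^{-\beta\hat H(0)}} .
\label{eq:F}
\end{equation}
Given the bridges, the colors are independent, and $\sigma_\gamma=-1$ has probability at most $e^{-h\ell(\gamma)}$.

Orient each loop upwards on even sites and downwards on odd sites.
Its winding number in time is $w_\gamma=\sum_{j:(j,0)\in\gamma}(-1)^j$.
Since $\sum_\gamma w_\gamma=0$, the total magnetization is $S^z=\frac12\sum_\gamma\sigma_\gamma w_\gamma=-\sum_{\gamma:\sigma_\gamma=-1}w_\gamma$. Hence
\begin{equation}
\mathbb P_h(S^z\ne0)\le\mathbb E_h\sum_{\gamma:\,w_\gamma\ne0}e^{-h\ell(\gamma)} .
\label{eq:wind}
\end{equation}
The sum has at most $N$ terms.

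Call the columns between neighboring sites alternately primal and dual.
A bridge cuts its own column and connects the two adjacent ones, and the loops separate primal clusters from dual clusters.
Suppose there are $k$ primal clusters, $n_p$ bridges in primal columns and $n_d$ in dual columns.
By Euler's formula, the number of loops is $2k+n_d-n_p-2g$, with $g\in\{0,1\}$.
Therefore $\mathbb P_0$ has a density between $1/4$ and $4$ with respect to the continuous-time random-cluster measure on the torus with cluster weight $q=4$, cut rate $1/4$ and connection rate $1$.
The ratio of these rates equals $q$, which is the self-dual critical point.

\subsection{Random-cluster estimates}

We use this continuous-time model and the critical $q=4$ model on $\mathbb Z^2$.
Both have the domain Markov property, the FKG inequality and monotonicity in boundary conditions \cite{Grimmett}.
We write $\phi^\xi_\Omega$ for the measure in a region $\Omega$ with boundary condition $\xi$, where $\xi=0$ means free, and $\phi$ for the unique infinite-volume measure.
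We quote two results.

\emph{Crossing estimates} (Ref.~\cite{DST} for $\mathbb Z^2$; Theorem 1.5 and Sec.~5 of Ref.~\cite{DLM} for continuous time).
A rectangle of bounded aspect ratio is crossed in a given direction by a primal path with probability at least $c$, and likewise by a dual path.
This is uniform in its size and in boundary conditions imposed at a distance comparable to that size.

\emph{Two-arm exponent} (Theorem 1.2 of Ref.~\cite{Chen}).
On $\mathbb Z^2$, the probability that both a primal and a dual path join a fixed box around the origin to distance $r$ is $r^{-1/2+o(1)}$.

The next three consequences of the crossing estimates are standard.
We include the arguments because we need them in both models.

(i) \emph{Mixing.}
For every event $A$ determined in $\Lambda_r$ and every $\xi$,
\begin{equation}
c\,\phi(A)\le\phi^\xi_{\Lambda_{2r}}(A)\le C\phi(A).
\label{eq:mix}
\end{equation}
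Indeed, $f=d\phi^\xi_{\Lambda_{2r}}/d\phi^0_{\Lambda_{2r}}$ is increasing.
Its conditional mean given the configuration in $\Lambda_r$ thus lies between $f_0\le1$ and $f_1\ge1$, its means in the annulus with the inner boundary free and wired.
Let $D$ be the event that a dual circuit runs around the annulus.
Tilting the inner-wired measure by $f$ gives another random-cluster measure, in which $D$ has probability at least $c$.
So the inner-wired mean of $f\mathbf 1_D$ is at least $cf_1$.
Conditioning on the innermost dual circuit shows that the same mean is at most $f_0$.
Hence $f_1\le f_0/c$, which gives Eq.~(\ref{eq:mix}).

(ii) \emph{Number of crossings.}
Let $K$ be the number of loop arcs crossing $\Lambda_{2r}\setminus\Lambda_r$.
There is $\kappa\in(0,1)$ such that, for all boundary conditions,
\begin{equation}
\mathbb E\,4^{\kappa K}\le C .
\label{eq:K}
\end{equation}
Each such arc borders a primal cluster of the annulus that crosses it, and each cluster borders at most two.
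Explore these clusters one at a time.
Each leaves a free boundary behind it, so a further one exists with conditional probability at most $1-c$.

(iii) \emph{Corridors.}
Suppose that one or two arcs, with union $\Gamma$, have been explored.
Let $\Omega$ be a region, and let $W$ be a union of components of $\Omega\setminus\Gamma$ that borders $\Gamma$ only on its primal sides.
Every increasing event $A$ determined in $W$ then satisfies
\begin{equation}
\mathbb P(A\mid\Gamma,\ \text{configuration outside }W)\ge\tfrac14\phi^0_\Omega(A).
\label{eq:corridor}
\end{equation}
The conditional law dominates the one with each primal side wired and the remaining boundary free.
Wiring the two sides to each other changes probabilities by a factor of at most $4$.
The resulting law dominates the restriction of $\phi^0_\Omega$ to $W$.
The same statement holds with primal and dual exchanged.

\subsection{Separating and joining arcs}

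This subsection applies to both models.
It adapts Kesten's idea of arm separation \cite{Kesten}; see Ref.~\cite{GMM} for a general treatment.

A \emph{chord} of a rectangle is an arc of a loop that joins two boundary points through the interior.
It divides the rectangle, and its boundary, into a primal side and a dual side.
Let $p(r)$ be the $\phi$-probability that the loop through $x$ reaches $\partial\Lambda_r(x)$.
By translation invariance and self-duality, it does not depend on $x$.
On this event, $x$ lies on a chord of $\Lambda_r(x)$.
We call this chord \emph{$\delta$-separated} if its endpoints are at least $\delta r$ apart.
We call $r$ \emph{$\theta$-regular} if $p(2r)\ge\theta p(r)$.

\medskip\noindent
\textbf{Lemma 1.}
\emph{For each $\theta>0$ there is $\delta>0$ such that, for all large $\theta$-regular $r$, the point $x$ lies on a $\delta$-separated chord of $\Lambda_r(x)$ with $\phi$-probability at least $\theta p(r)/2$.}

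\emph{Proof.}
Explore the chord $\alpha$, and suppose that its endpoints $u,v$ are closer than $\delta r$.
One side of $\partial\Lambda_r(x)$, say the primal side, then lies in $\Lambda_{\delta r}(u)$.
Take $c\ln(1/\delta)$ disjoint annuli $\Lambda_{2\rho}(u)\setminus\Lambda_\rho(u)$ with $2\delta r\le\rho\le r/4$.
The chord crosses each of them.

In one annulus, let $W$ consist of the components of the complement of $\alpha$ that meet the exterior of $\Lambda_r(x)$.
This set enters the square only through its dual side, so it borders only the dual side of $\alpha$.
Any circuit around the annulus crosses the outward normal ray from $u$ an odd number of times.
So does one of the pieces into which $\alpha$ cuts that circuit, and this piece lies in $W$.
By Eq.~(\ref{eq:corridor}) and the crossing estimates, $W$ contains a dual path of this kind with conditional probability at least $c$.
Together with the dual side of $\alpha$, the path forms a dual circuit around $u$ inside $\Lambda_{3r/2}(x)$, which confines the loop.

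The loop therefore reaches $\partial\Lambda_{2r}(x)$ with conditional probability at most $C\delta^c$. Thus
\[
\theta p(r)\le p(2r)\le\phi(\text{$\delta$-separated chord})+C\delta^cp(r).
\]
Choose $\delta$ so that $C\delta^c\le\theta/2$. \hfill$\square$

\medskip\noindent
\textbf{Lemma 2.}
\emph{Let $\alpha_2$ be a $\delta$-separated chord of $R_2=\Lambda_r(x)$, with $r$ large.
Let $\alpha_1$ be a chord of a rectangle $R_1$ at distance at least $5r$ from $R_2$, in one of two situations:}

\emph{(a) $R_1=\Lambda_r(y)$ with $|x-y|=10r$, and $\alpha_1$ is $\delta$-separated.}

\emph{(b) The sides of $R_1$ are at least $100r$ long, and $\alpha_1$ runs between two opposite sides.
It ends at a tip on the side facing $R_2$, within $20r$ of $x$ and at least $10r$ from the corners.}

\emph{Condition on the two chords and on anything outside $\Lambda_{50r}(x)$.
With probability at least $c(\delta)$, the chords belong to one loop.
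In case (b), on the same event, the loop continued from the tip traverses $\alpha_2$ before leaving the convex hull of $\alpha_1\cup\Lambda_{50r}(x)$.}

\emph{Proof.}
On each $\partial R_i$, choose a primal gate and a dual gate.
For a square, take the midpoints of the two boundary arcs.
In case (b), take the points at distance $r$ on either side of the tip.
Outside $R_1\cup R_2$, join the primal gates by one corridor and the dual gates by another.
The corridors can have width and mutual distance $c\delta r$, have length $O(r)$, and lie in $\Lambda_{50r}(x)$.
Such corridors exist for all gate positions, since they may wind around $R_2$.

Prolong the primal corridor through each $R_i$ to slightly beyond its dual gate, and call the result $\Omega$.
Let $W$ be the component of $\Omega\setminus(\alpha_1\cup\alpha_2)$ containing the original corridor.
It meets each $R_i$ only on its primal side.
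A path along all of $\Omega$ must meet both chords, so it contains a path in $W$ joining them.
The crossing estimates, FKG and Eq.~(\ref{eq:corridor}) give such a primal path with probability at least $c(\delta)$.
The corresponding dual region is disjoint from $W$.
Conditionally on the primal path, it contains a dual path joining the dual sides with probability at least $c(\delta)$.

The two paths and the portions of the chords between their landing points form a Jordan curve $\mathcal J$.
This curve arrives at each chord from one side and leaves from the other.
The two ends of each chord therefore lie on opposite sides of $\mathcal J$.
A loop cannot cross a primal or dual path, so it can cross $\mathcal J$ only along $\alpha_1$ or $\alpha_2$.
The loop that crosses along $\alpha_1$ must thus return along $\alpha_2$.

In case (b), $\mathcal J$ lies strictly on one side of the line on which $\alpha_1$ starts.
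The starting point is therefore outside $\mathcal J$, and the tip is inside.
The continuation stays inside until it traverses $\alpha_2$. \hfill$\square$

\subsection{Loop exponent in continuous time}

We transfer the two-arm exponent through an equal-time correlation that the two models share.

\medskip\noindent
\textbf{Lemma 3.}
\emph{In the continuous-time model, $p(r)=r^{-1/2+o(1)}$.
For fixed $\epsilon\in(0,1)$ and large $R$, the interval $[R^{1-\epsilon},R]$ contains a $2^{-2/\epsilon}$-regular scale.}

\emph{Proof.}
The second assertion holds in either model as soon as $p(r)\ge1/r$ for large $r$.
Otherwise, multiplying over the dyadic scales in the interval would give $p(2R)\le C_\epsilon R^{-2}$.

Let $G_N(n)=4(-1)^n\langle\hat S^z_0\hat S^z_n\rangle$ in the unique singlet ground state at $h=0$.
It is the limit, as $\beta\to\infty$, of the $\mathbb P_0$-probability that $(0,0)$ and $(n,0)$ lie on one loop.

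It is also the corresponding limit for the model on $\mathbb Z^2$, on a torus with $N$ vertical medial edges per row.
Orienting the loops independently gives the six-vertex model with weights $(1,1,2)$ \cite{BKW}.
Its transfer matrix commutes with the rotated Heisenberg Hamiltonian, and the square of that matrix commutes with the rotated total spin \cite{Baxter}.
By the Perron--Frobenius theorem, the positive Heisenberg ground state is its strictly leading eigenvector in the sector $S^z=0$.
Every spin multiplet meets this sector, so that vector is strictly leading overall.
Finally, the correlation of two arrows in a row is $(-1)^n$ times the probability that they lie on one loop.

Take $N$ much larger than $r$.
If two points at distance $10r$ share a loop, that loop reaches distance $2r$ from each.
Equation~(\ref{eq:mix}) and Lemmas 1 and 2(a) thus give, in either model,
\[
G_N(10r)\le Cp(2r)^2,\qquad
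G_N(10r)\ge c_\theta\,p(r)^2\quad\text{if $r$ is $\theta$-regular}.
\]
For the two models $A,B$, in either order, it follows that $p_A(r)\le C_\theta p_B(r)$ at scales that are $\theta$-regular for $A$.

On $\mathbb Z^2$, primal and dual arms cross an annulus exactly when a loop does, so $p(r)=r^{-1/2+o(1)}$ there.
Take $A=\mathbb Z^2$ and a regular scale in $[R,R^{1/(1-\epsilon)}]$.
Since $p$ is decreasing and $\epsilon$ is arbitrary, this gives $p(R)\ge R^{-1/2-o(1)}$ in continuous time.
That model therefore has regular scales as well.
Exchanging the roles and choosing a regular scale in $[R^{1-\epsilon},R]$ gives the upper bound. \hfill$\square$

\medskip
We shall use the resulting estimate
\begin{equation}
\int_{\Lambda_r}\!dx\int_{\Lambda_r}\!dy\;p(|x-y|/5)^2\le r^{3+o(1)} .
\label{eq:second}
\end{equation}
All remaining arguments concern continuous time.

\subsection{Absence of short arcs}

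Fix $\epsilon\in(0,1/10)$ and put $\lambda=a^{3/2-4\epsilon}$.
A box $B$ of side $4a$ is \emph{bad} if it contains an arc of diameter at least $a$ and length less than $\lambda$.
Aizenman and Burchard obtained lower bounds on the dimension of random curves from crossing estimates \cite{AB}.
We need the sharp exponent and a strong tail bound.

\medskip\noindent
\textbf{Lemma 4.}
\emph{For large $a$, and any boundary condition on the concentric box of side $8a$, the box $B$ is bad with probability at most $\exp(-a^{\epsilon/2})$.}

\emph{Proof.}
By Lemma 3, choose a regular scale $r\in[a^{1-2\epsilon},a^{1-\epsilon}]$, with $\theta$ depending only on $\epsilon$.
Divide $B$ into strips of width $a/2$ in each of the two directions.
An arc of diameter at least $a$ has a subarc that crosses one of these strips through its interior.

Fix a strip and a starting point on its first boundary line.
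A horizontal line has $O(a)$ starting points.
For a vertical line, first condition on its bridges in $B$.
They are dominated by a Poisson process of bounded rate, so their mean number is $O(a)$.

Draw lines parallel to the starting line, at distances $100kr$ for $k=1,2,\ldots$
Explore the arc from its starting point, and discard it if it returns to the starting line or leaves $B$.
Suppose that it has just reached line $k$ for the first time.
The explored arc is then a chord of the rectangle cut from the larger box by lines $0$ and $k$.

Let $Q$ be the square of side $r$ centered $10r$ ahead of the tip.
Let $X$ be the length in $Q$ of the continuation of the loop, up to its first arrival at line $k+1$ or its closure.
For $x\in Q$, the square $\Lambda_{2r}(x)$ is unexplored.
By Eq.~(\ref{eq:mix}) and Lemma 1, $x$ lies on a separated chord with conditional probability at least $c_\epsilon p(r)$.
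By Lemma 2(b), the continuation then visits $x$ before line $k+1$ with probability at least $c_\epsilon$.
Thus, conditionally on the exploration,
\[
\mathbb EX\ge c_\epsilon r^2p(r)=r^{3/2-o(1)} .
\]

If two points $x,y\in Q$ are both visited, the loop reaches distance $|x-y|/5$ from each.
Applying Eq.~(\ref{eq:mix}) in two disjoint squares, and then Eq.~(\ref{eq:second}), gives $\mathbb EX^2\le r^{3+o(1)}$.
For large $a$ we have $\lambda\le\mathbb EX/2$, so the Paley--Zygmund inequality yields
\[
\mathbb P(X\ge\lambda\mid\text{exploration})\ge\frac{(\mathbb EX)^2}{4\,\mathbb EX^2}\ge a^{-o(1)} ,
\]
uniformly in the explored arc.

A crossing of length less than $\lambda$ must have $X<\lambda$ at each of at least $ca/r\ge ca^\epsilon$ successive lines.
This has probability at most $\exp(-a^{\epsilon-o(1)})$.
Summing over strips and starting points costs a factor $Ca$. \hfill$\square$

\subsection{Energy gained from the staggered field}

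From now on $a$ is a power of two, and $N$ and $\beta$ are multiples of $16a$.
We divide the torus into \emph{cells} of side $a$.
The cells fall into 16 classes according to their coordinates modulo $4a$.

\medskip\noindent
\textbf{Lemma 5.}
\emph{Uniformly in $N$, $\beta$ and $h\ge0$, as $a\to\infty$,}
\begin{equation}
\ln\mathbb E_0F_h\le\frac{N\beta}{a^2}\left(C+h^2a^{3+o(1)}\right).
\label{eq:free}
\end{equation}

\emph{Proof.}
For a cell $Q=\Lambda_{a/2}(x)$, put $Q'=\Lambda_a(x)$, $Q''=\Lambda_{2a}(x)$ and $M_Q=\frac12\int_Q\sigma$.
Let $\ell_Q$ denote length inside $Q$.
Since $\mathbb E_0F_h=\mathbb E_0\exp(h\sum_QM_Q)$, H\"older's inequality reduces the problem to a single class, with $h$ replaced by $b=16h$.

Cut the loops along the boundaries $\partial Q'$ of that class.
Averaging over the colors gives $\prod_\gamma\cosh[b\sum_Q\ell_Q(\gamma)/2]\le\prod_QY_Q$, where
\[
Y_Q=\prod_{\text{loops }\gamma\subset Q'}\cosh\frac{b\ell_Q(\gamma)}2\prod_{\text{chords }\alpha\text{ of }Q'}e^{b\ell_Q(\alpha)/2}.
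\]
The squares $Q''$ in a class have disjoint interiors.
By Eq.~(\ref{eq:mix}), it is enough to bound the mean of $Y_Q$ under $\phi^0_{Q''}$, at the cost of a constant factor per cell.

Only chords that reach $Q$ contribute, and their number is at most the number $K$ of arcs crossing $Q'\setminus Q$.
For $u,v\ge0$ we have
\[
e^u\le2^\kappa\cosh(u/\kappa),\qquad \cosh u\cosh v\le\cosh(u+v).
\]
Hence $Y_Q\le2^{\kappa K}\prod_\gamma\cosh[b\ell_Q(\gamma)/2\kappa]$, where the product is over all loops of the free system in $Q''$.
The Cauchy--Schwarz inequality and Eq.~(\ref{eq:K}) give
\[
\mathbb EY_Q\le C\left(\mathbb E\,e^{2bM_Q/\kappa}\right)^{1/2},
\]
with these loops colored independently and uniformly.

The function $z\mapsto\mathbb Ee^{zM_Q}$ has only imaginary zeros, by the quantum Lee--Yang theorem \cite{Asano}.
To check its hypothesis, discretize time.
The colored system is then a contraction of tensors with generating polynomial
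\[
(1+z_1z_3)(1+z_2z_4)+\tau(1+z_1z_2)(1+z_3z_4),\qquad\tau>0 .
\]
A zero in the open unit polydisc would force $z_1,z_4$ and $-1/z_2,-1/z_3$ to interlace on a circle.
This is impossible, since the first pair lies inside the unit disc and the second outside.
Asano contraction and Hurwitz's theorem give the assertion.

The function is also even and of exponential type.
It therefore equals $\prod_i(1+z^2/y_i^2)$ with real $y_i$, and is at most $\exp(z^2\mathbb EM_Q^2/2)$ for real $z$ \cite{Newman}.
Finally, by Eqs.~(\ref{eq:mix}) and (\ref{eq:second}),
\[
\mathbb EM_Q^2=\tfrac14\int_Q\!dx\int_Q\!dy\;\phi^0_{Q''}(x,y\text{ on one loop})\le a^{3+o(1)} .
\]
Multiplying over the cells proves Eq.~(\ref{eq:free}). \hfill$\square$

\subsection{Gap to the magnetized sectors}

Let $E_0$ be the ground-state energy, and let $E_0+\Delta_\perp$ be the lowest energy with $S^z\ne0$.
Then
\begin{equation}
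\mathbb P_h(S^z\ne0)\ge2^{-N}e^{-\beta\Delta_\perp}.
\label{eq:sector}
\end{equation}
We first record the elementary bound
\begin{equation}
\Delta_\perp\ge\max\{h,2/N\}.
\label{eq:easy}
\end{equation}
A loop that winds in time has length at least $\beta$, so Eqs.~(\ref{eq:wind}) and (\ref{eq:sector}) give $\Delta_\perp\ge h$.

For the second bound we use Gaussian domination \cite{KLS}.
Write $\hat S^z_j\hat S^z_{j+1}=\frac12(\hat S^z_j+\hat S^z_{j+1})^2-\frac14$.
Gaussian domination states that subtracting real constants inside these squares cannot lower the ground-state energy.
It holds in the presence of $h$, because rotating the odd spins by $\pi$ about the $y$ axis turns the staggered field into a real, reflection-symmetric on-site term.
Subtracting the same constant $b$ on every bond gives $\hat H-2b\hat S^z+Nb^2/2\ge E_0$.
In the sector $S^z=k$, the choice $b=2k/N$ gives $\hat H\ge E_0+2k^2/N$.

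\medskip\noindent
\textbf{Lemma 6.}
\emph{Fix $\epsilon\in(0,1/10)$. If $a$ is large, $16a$ divides $N$, and $h\le a^{-3/2}$, then}
\[
\Delta_\perp\ge\min\{1/a,\ h\lambda/(32a)\}.
\]

\emph{Proof.}
The measure $\mathbb P_h$ is reflection positive about horizontal lines and about vertical lines midway between sites.
In the first case, condition on the colors along the two reflection lines.
In the second, condition on the bridges crossing these lines and on the colors just above and below each of them.
In both cases, the two halves become independent with mirror-image laws.

Tile the torus by $n_B=N\beta/(16a^2)$ boxes of side $4a$.
Badness is invariant under the reflections.
By the chessboard estimate \cite{FILS}, any $k$ specified boxes are all bad with probability at most $\zeta^k$, where
\[
\zeta^{n_B}=\mathbb P_h(\text{every box is bad}).
\]
Since $F_h\ge1$ and $F_h^2\le F_{2h}$, Eq.~(\ref{eq:F}) gives
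\[
\zeta^{2n_B}\le\mathbb P_0(\text{every box is bad})\;\mathbb E_0F_{2h}.
\]
Apply Lemma 4 to a quarter of the boxes, chosen so that their doubles have disjoint interiors.
Apply Lemma 5 to the second factor, using $h^2a^3\le1$.
The result is
\begin{equation}
\zeta\le\exp\left(-\tfrac18a^{\epsilon/2}+a^{o(1)}\right),
\end{equation}
which tends to zero uniformly in $N$, $\beta$ and $h\le a^{-3/2}$.

A loop that winds in time visits a connected set of $n\ge\beta/a$ cells.
From each of them it runs to the boundary of the surrounding $3\times3$ block, along an arc of diameter at least $a$.
At least $n/16$ of the cells belong to one class.
Their blocks lie in distinct boxes of a single tiling, and each such box that is not bad contributes at least $\lambda$ to the length.

If the loop is shorter than $\beta\lambda/(32a)\le n\lambda/32$, at least $n/32$ of these boxes must be bad.
There are at most $NC^n$ connected sets of $n$ cells meeting time zero, and at most $16\cdot2^n$ choices of the class and the bad boxes.
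For large $a$, the probability that such a loop exists is therefore at most
\[
16N\sum_{n\ge\beta/a}\left(2C\zeta^{1/32}\right)^n\le CNe^{-\beta/a}.
\]
Equation~(\ref{eq:wind}) now yields
\[
\mathbb P_h(S^z\ne0)\le CN^2e^{-\beta/a}+Ne^{-\beta h\lambda/(32a)}.
\]
Compare with Eq.~(\ref{eq:sector}) and let $\beta\to\infty$ at fixed $N$. \hfill$\square$

\subsection{Gap within the spin-balanced sector}

A polynomial is \emph{stable} if it has no zero when all its variables lie in the open upper half-plane.
Stability was used in Ref.~\cite{Wei} to compare the lowest energies of different sectors.
We use it to bound the second level of one sector.

\medskip\noindent
\textbf{Lemma 7.}
\emph{The ground state is unique, and $\Delta_N(h)=\Delta_\perp$.}

\emph{Proof.}
By Eq.~(\ref{eq:easy}), every ground state has $S^z=0$.
By the Perron--Frobenius theorem, it is unique and has positive amplitudes $\psi_0(X)$ in the rotated basis, where $X$ is the set of up spins.

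Put $T(X,Y)=\langle X|e^{-t\hat H}|Y\rangle$ and
\[
P(x,y)=\sum_{X,Y}T(X,Y)\prod_{i\in X}x_i\prod_{j\notin Y}y_j .
\]
This is the symbol of $e^{-t\hat H}$ in the sense of Borcea and Br\"and\'en.
Stability of symbols is preserved by products of invertible operators and by nonzero limits \cite{BB}.
A quadratic form with nonnegative coefficients is stable exactly when it has one positive eigenvalue \cite{COSW}.
The symbol of $1+\tau\hat Q_j$ on its two sites is
\[
x_1x_2+y_1y_2+(1+\tau)(x_1y_2+x_2y_1)+\tau(x_1y_1+x_2y_2).
\]
Its Hessian has eigenvalues $2+2\tau$, $0$, $-2\tau$ and $-2$, so it is stable.
The field factors have linear symbols with positive coefficients.
Hence $P$ is stable, by the Trotter formula.

Take balanced configurations $X=R\cup\{i\}$ and $Y=R\cup\{j\}$.
In the variables of all sites other than $i,j$, extract the coefficient of $\prod_{k\in R}x_k\prod_{k\notin X\cup Y}y_k$.
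This uses only differentiation and evaluation at zero, so it leaves a stable quadratic form in $x_i,x_j,y_i,y_j$.
The products of the coefficients of complementary monomials are
\[
A=T(X,X)T(Y,Y),\qquad B=T(X,Y)^2,\qquad D=T(R,R)\,T(X\cup Y,X\cup Y).
\]
The Hessian has one positive eigenvalue, so its determinant $A^2+B^2+D^2-2(AB+AD+BD)$ is nonpositive.
The configurations $R$ and $X\cup Y$ have $S^z=\mp1$. Therefore
\begin{equation}
(A-B)^2\le2D(A+B)\le4e^{-t(4E_0+2\Delta_\perp)} .
\label{eq:minor}
\end{equation}

Let $\psi_\mu$ be real orthonormal eigenvectors in the balanced sector, with energies $E_0<E_1\le\cdots$.
The Cauchy--Binet formula gives
\[
A-B=\sum_{\mu<\nu}e^{-t(E_\mu+E_\nu)}\left[\psi_\mu(X)\psi_\nu(Y)-\psi_\mu(Y)\psi_\nu(X)\right]^2 .
\]
The ratio $\psi_1/\psi_0$ is not constant, and single exchanges connect all balanced configurations.
We can thus choose $X,Y$ so that the term $(\mu,\nu)=(0,1)$ is nonzero.
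Letting $t\to\infty$ in Eq.~(\ref{eq:minor}) gives $E_1\ge E_0+\Delta_\perp$. \hfill$\square$

\subsection{Proof of the theorem}

\emph{Lower bound on the gap.}
By Lemma 7, it suffices to bound $\Delta_\perp$.
If $s=1/N$, or if $s$ exceeds a fixed constant, Eq.~(\ref{eq:easy}) is enough.
Otherwise $h=s^{3/2}$ is small.
Let $a$ be the power of two with $1/(32s)<a\le1/(16s)$.
Then $16a$ divides $N$, and $(32a)^{-3/2}\le h\le a^{-3/2}$.
Lemma 6 gives $\Delta_N(h)\ge cs^{1+4\epsilon}$, with $\epsilon$ arbitrarily small.

\emph{Upper bound on the magnetization.}
We may assume that $s$ is small, and choose $a$ in the same way.
The energy density $e(h)=E_0/N$ is even and concave, with $e'=-m_N$.
Letting $\beta\to\infty$ in Lemma 5 gives $e(0)-e(h)\le Ca^{-2}+h^2a^{1+o(1)}$.
With $h_*=s^{3/2}\ge h$,
\[
m_N(h)\le m_N(h_*)\le\frac{e(0)-e(2h_*)}{h_*}\le s^{1/2-o(1)} .
\]

\emph{Upper bound on the gap.}
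We use the twist of Affleck and Lieb \cite{AL}, about an axis perpendicular to the field.
In the original basis, and for an integer $1\le L<N/2$, put
\[
\hat U=\prod_{|j|\le L}e^{i\vartheta_j\hat S^x_j},\qquad\vartheta_j=\pi(1+j/L).
\]
The reflection $j\to-j$, combined with a global rotation by $\pi$ about $z$, preserves $\hat H$.
It sends $\hat U$ to $(-1)^{2L+1}\hat U=-\hat U$.
Both $\hat U\psi_0$ and $\hat U^\dagger\psi_0$ are therefore orthogonal to $\psi_0$.

Average their excitation energies.
Each of the $2L$ twisted bonds contributes at most $\frac12[1-\cos(\pi/L)]$.
The field contributes $hm_N\sum_j(1-\cos\vartheta_j)=2Lhm_N$. Hence
\begin{equation}
\Delta_N(h)\le\frac{\pi^2}{2L}+2Lh\,m_N(h).
\label{eq:twist}
\end{equation}
Taking $L=\max\{1,\lfloor1/(4s)\rfloor\}$ and inserting the bound on $m_N$ completes the proof of Eq.~(\ref{eq:main}).

\emph{Lower bound on the magnetization.}
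If $N\ge1/h$ and $h$ is small, the lower bound on the gap allows $L=\lceil\pi^2/\Delta_N\rceil$ in Eq.~(\ref{eq:twist}).
This gives $m_N\ge c\Delta_N^2/h\ge h^{1/3+o(1)}$, and Eq.~(\ref{eq:exponents}) follows. \hfill$\square$

\subsection{Duration of the passage}

We now prove the corollary.
The N\'eel state aligned with the field has energy at most $E_0+N/2$, and the gap is at least $h$.
Its infidelity with the ground state is thus at most $\eta/4$ when $h\ge2N/\eta$.
Cover the range below such a field by $[0,N^{-3/2}]$ and successive dyadic intervals.
There are $n_0=O(\ln N)$ intervals, for fixed $\eta$.

On an interval $I$, let $g_I$ be the smallest gap and let $\mu_I$ be the increase of $m_N$.
The theorem, together with $\Delta_N\ge h$ at large fields, gives
\begin{equation}
1/g_I\le N^{1+o(1)},\qquad |I|\,\mu_I/g_I^2\le N^{o(1)} .
\label{eq:interval}
\end{equation}

For the real normalized ground state $\psi(h)$, perturbation theory gives $\|\psi'(h)\|^2\le Nm_N'(h)/[2\Delta_N(h)]$.
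Divide $I$ into $n_I$ equal steps.
By the Cauchy--Schwarz inequality,
\[
\sum_i\left[1-|\langle\psi(h_i)|\psi(h_{i+1})\rangle|^2\right]\le\frac{|I|}{n_I}\int_I\|\psi'\|^2dh\le\frac{N|I|\mu_I}{2n_Ig_I}.
\]
Choose $n_I=1+\lfloor2n_0N|I|\mu_I/(\eta g_I)\rfloor$.
The losses over all intervals then sum to at most $\eta/4$, and the total number of steps is polynomial in $N$.

At each field value, wait for a sum of $k$ independent times, each uniform in $[0,4/g_I]$ \cite{BKS}.
On average, this multiplies every coherence between the ground state and an excited state by a factor of modulus at most $2^{-k}$.
The next step therefore reduces the mean ground-state population by at most $1-|\langle\psi(h_i)|\psi(h_{i+1})\rangle|^2+2^{1-k}$.
With $k=O(\ln N)$, the terms $2^{1-k}$ sum to at most $\eta/2$.

The mean final fidelity is at least $1-\eta$, so some fixed choice of waiting times attains it.
By Eq.~(\ref{eq:interval}), the duration is at most
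\[
\sum_I\frac{4k(n_I+1)}{g_I}\le N^{1+o(1)} . \qquad\square
\]

\end{document}
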